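\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\ms}{\mathsf s}
\newcommand{\mt}{\mathsf t}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Lyapunov exponents and soft-edge universality for random products of finitely many Ginibre matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\ge2$ independent $N\times N$ complex Ginibre matrices and form long products, choosing each factor independently among these $d$ matrices. The step distribution has finite support, and none of the exact formulas for independent Ginibre factors applies. We prove that the principal large $N$ laws of the independent model persist. The Lyapunov spectrum obeys the triangle law. The $k$-th Lyapunov exponent is $\frac12\log\Lambda-\frac{2k-1}{4N}+O(N^{-3/2+\eps})$, where $\Lambda$ is the spectral radius of an explicit positive map and $N\log\Lambda$ is asymptotically Gaussian. Conditionally on the matrices, the largest singular values of a product of $M\sim\gamma N$ factors converge to the determinantal process that interpolates between Airy and Gaussian statistics. The last two results follow from a deterministic criterion, which also covers matrices with Gaussian rational entries.
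\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Random products of a fixed family of matrices}

The theorems of Furstenberg and Kesten \cite{FK} and of Oseledets \cite{Os} attach $N$ Lyapunov exponents to a random walk on $\mathrm{GL}_N$. The qualitative theory of these exponents asks very little of the step distribution. They are distinct as soon as its support generates a Zariski dense semigroup \cite{GR,GM}, and two generic matrices suffice for this. The quantitative theory is much narrower. Kingman \cite{Ki} singled out the calculation of the exponents as a basic problem, and the precise laws known in high dimension concern walks that draw a fresh random matrix at every step. In this paper we establish such laws for walks with as few as two possible steps.

Fix $d\ge2$ and a probability vector $p=(p_1,\dots,p_d)$ with positive entries, and put
\[
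\theta=\sum_jp_j^2,\qquad p_*=\max_jp_j<1 .
\]
Let $X_1,\dots,X_d$ be independent $N\times N$ complex Ginibre matrices, whose entries are independent centred complex Gaussians of variance $1/N$. They are drawn once and then kept fixed. Let $\omega_1,\omega_2,\dots$ be independent letters in $\{1,\dots,d\}$ with law $p$. We study
\begin{equation}\label{eq:Y}
Y_M=X_{\omega_M}\cdots X_{\omega_2}X_{\omega_1}.
\end{equation}
We write $\mathbb P,\mathbb E$ for the randomness of the matrices, and $\bP,\bE$ for that of the letters, given the matrices. If $s_1\ge\dots\ge s_N$ denote singular values, the Lyapunov exponents
\[
\lambda_i=\lim_{M\to\infty}\frac1M\log s_i(Y_M)
\]
exist $\bP$-almost surely and are functions of $X=(X_1,\dots,X_d)$.

\subsection{Independent factors and the critical kernel}

Suppose for comparison that all factors are independent Ginibre matrices. Then the exponents are $\frac12(\psi(N-i+1)-\log N)$, with $\psi$ the digamma function \cite{Ne,Fo}. Globally this gives Newman's triangle law: the numbers $e^{\lambda_i}$ have limiting density $2x$ on $[0,1]$. At the edge it gives $\lambda_k=-\frac{2k-1}{4N}+O(N^{-2})$.

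The singular values of the independent product form a determinantal process \cite{AIK,KZ}. For fixed $M$, Liu, Wang and Zhang \cite{LWZ} found the sine kernel in the bulk and the Airy kernel at the soft edge. When $M/N\to\gamma\in(0,\infty)$, the Airy kernel is replaced by
\begin{equation}\label{eq:K}
K_\gamma(x,y)=\int_{1-i\infty}^{1+i\infty}\frac{ds}{2\pi i}\oint\frac{dt}{2\pi i}\,\frac1{s-t}\,\frac{\Gamma(t)}{\Gamma(s)}\,\frac{e^{\gamma s^2/2-ys}}{e^{\gamma t^2/2-xt}},
\end{equation}
where the $t$-contour lies in $\operatorname{Re}t<1$ and encircles $0,-1,-2,\dots$ counterclockwise \cite{ABK,LWW}. Precisely, by \cite[Theorem 1.2]{LWW}, the correlation kernel of the points $\log s_i^2-\log N+\frac{M+1}{2N}$ converges locally uniformly to $K_\gamma$, and the distribution function of the largest point converges to the continuous function $F_\gamma(x)=\det(I-K_\gamma)_{L^2(x,\infty)}$. This family interpolates between the Tracy--Widom and Gaussian laws.

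The same edge limit was obtained by Ahn \cite{Ah} for a class of unitarily invariant factors, and by Wang and Wolfs \cite{WW} for the DMPK ensemble. Hanin and Jiang \cite{HJ} extended the global law to factors with independent non-Gaussian entries. For transfer matrices with Gaussian blocks, Drogin \cite{Dr} bounded the gaps between exponents from below by the order of the inverse dimension, using smoothness of the law of the product. All these step distributions are continuous.

Less is known when factors repeat. The squared singular values of a fixed power or word follow the Fuss--Catalan law \cite{AGT,DP}, and powers of growing order are studied in \cite{SD}. Free probability produces the triangle law if $N\to\infty$ first and $M\to\infty$ afterwards \cite{Ka,HM}. The exponents $\lambda_i$ are defined by the opposite order of limits. Subadditivity converts the free calculation into upper bounds for $\lambda_1+\dots+\lambda_k$, but gives no lower bound. To our knowledge, the large $N$ asymptotics of the exponents of \eqref{eq:Y} have not been determined for any $d\ge2$.

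\subsection{Statement of the main results}

\begin{thm}[Triangle law]\label{thm:triangle}
For every $\alpha\in(0,1)$, as $N\to\infty$,
\[
\lambda_{\lceil\alpha N\rceil}\longrightarrow\tfrac12\log(1-\alpha)\qquad\text{in probability}.
\]
Equivalently, the empirical distribution of the $e^{\lambda_i}$ converges to $2x\,dx$ on $[0,1]$.
\end{thm}

Let $\Lambda$ be the spectral radius of the positive map on $N\times N$ matrices
\begin{equation}\label{eq:E}
\cE(B)=\sum_{j=1}^dp_jX_j^*BX_j .
\end{equation}
At the edge, this one number carries the whole dependence on $X$.

\begin{thm}[Largest exponents]\label{thm:edge}
For fixed $k\ge1$ and $\eps>0$, with probability tending to one,
\begin{equation}\label{eq:edge}
\Big|\lambda_k-\frac12\log\Lambda+\frac{2k-1}{4N}\Big|\le N^{-3/2+\eps}.
\end{equation}
Moreover, $N\log\Lambda$ converges in law to a centred Gaussian of variance $\theta/(1-\theta)$.
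\end{thm}

In particular $N(\lambda_k-\lambda_{k+1})\to\frac12$, which is the value for independent factors.

\begin{thm}[Soft edge universality]\label{thm:crit}
Let $M/N\to\gamma\in(0,\infty)$. The conditional law given $X$ of the point process
\[
\log s_i(Y_M)^2-M\log\Lambda-\log N+\frac\gamma2,\qquad i=1,\dots,N,
\]
converges in probability to the law of the determinantal process with kernel $K_\gamma$. The conditional distribution function of its largest point converges in probability to $F_\gamma$.
\end{thm}

\begin{rmk}
Given $X$, the product \eqref{eq:Y} contains only $O(M)$ random bits, and the limit in Theorem \ref{thm:crit} does not depend on $d$ or $p$. Any positive entropy per step therefore produces the same local statistics as $N^2$ new Gaussian variables per step. For $d=1$, Theorem \ref{thm:edge} is false; see Section \ref{sec:other}.
\end{rmk}

\subsection{About the proof}

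The difficulty is that after many steps the transported vectors depend on $X$ in an uncontrolled way. We therefore prove estimates that hold simultaneously for \emph{all} initial subspaces. There are three of them.

For subspaces of dimension proportional to $N$, we show that a run of the letter $1$ pushes any subspace close to a small family that depends on $X_1$ only. One application of $X_2$ then puts it in general position. The use of a small covering number is inspired by Voiculescu's free entropy argument \cite{Vo}, and the triangular model behind it is that of \cite{DH}.

For subspaces of fixed dimension, we show that the moment operators of a word of length $O(\log N)$ barely change when its middle letter is replaced by a fresh Ginibre matrix. Iteration reduces moments of arbitrary vectors to moments of traces. This is a non-unitary analogue of the expander estimates of \cite{Ha,HH,BC}. That the slow modes are indexed by permutations is familiar from replica calculations \cite{DLNZ}.

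Finally, a subspace may be caught near the kernels of the $X_j$, where such moment estimates say nothing. We show that it escapes, by exhibiting a quantity that decreases along the walk in the Fock space model of circular elements. This nonlinear relative of Haagerup's inequality \cite{Haa} is transferred to matrices by strong convergence \cite{HT}.

The last two estimates identify the evolution of $k\times k$ Gram matrices. We recover singular values from Gram matrices in the spirit of Olshanski and Vershik \cite{OV}.

Section \ref{sec:proofs} derives the theorems from four lemmas, which are proved in Section \ref{sec:lemmas}. Section \ref{sec:other} discusses other models.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Notations and admissible tuples}

For a word $w=w_1\cdots w_n$ we put $Y_w=X_{w_n}\cdots X_{w_1}$ and $|w|=n$, so that $Y_{wu}=Y_uY_w$. The $\sigma$-field $\cF_t$ is generated by the first $t$ letters. We write $\tr=N^{-1}\Tr$, and $\|\cdot\|$, $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms. Maps acting on matrices carry the operator norm induced by $\|\cdot\|_2$. The product of the singular values of $B$ restricted to a subspace $V$ is $\vol(B|V)$. The abbreviation \emph{whp} means with $\mathbb P$-probability tending to one.

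We write $a\prec b$, or $a=O_\prec(b)$, if $\|a\|\le N^\eps b$ for each $\eps>0$ and all large $N$. An estimate holds for \emph{short} words if it holds uniformly for $|w|\le A\log N$, for each fixed $A$.

On operators $B$ on $(\C^N)^{\otimes m}$ define
\[
\cE_m(B)=\sum_jp_j(X_j^*)^{\otimes m}BX_j^{\otimes m},\qquad
\mathcal G_m(B)=N^{-m}\sum_{\sigma\in S_m}\Tr(\sigma^{-1}B)\,\sigma ,
\]
where permutations act on the tensor factors. Thus $\cE_1=\cE$ and $\cE_m^n(B)=\bE\,(Y_n^*)^{\otimes m}BY_n^{\otimes m}$. By Wick's formula, $\mathcal G_m(B)$ is the mean of $(G^*)^{\otimes m}BG^{\otimes m}$ over a Ginibre matrix $G$. We also set
\[
a_n=\tr\cE^n(I),\qquad \ell_m=\Big\lceil\frac{(4m+6)\log N}{\log(1/p_*)}\Big\rceil .
\]

A deterministic sequence of tuples $X$, indexed by an infinite set of dimensions $N$, is called \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] For each $q\ge1$ and short words $w$, with $n=|w|$,
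\[
\Tr(Y_w^*Y_w)^q=\frac N{nq+1}\binom{nq+q}{q}+O_\prec(1).
\]
\item[(A2)] For each $m\ge1$, with $\ell=\ell_m$, we have $\cE_m^{2\ell+1}-\cE_m^\ell\,\mathcal G_m\,\cE_m^\ell\prec N^{-1/3}$.
\item[(A3)] For each noncommutative polynomial $P$, $\|P(X,X^*)\|\to\|P(c,c^*)\|$, where $c_1,\dots,c_d$ are free circular elements.
\item[(A4)] $\|X_j^{-1}\|\le N^3$ for all $j$ and large $N$.
\end{itemize}
Taking $q$ large in (A1) shows that
\begin{equation}\label{eq:norm}
Y_w\prec1\qquad\text{for short words}.
\end{equation}

\begin{lem}\label{lem:adm}
Let $X$ be the Ginibre tuple.
\begin{itemize}
\item[(i)] Every sequence of dimensions tending to infinity has a subsequence along which $X$ is almost surely admissible.
\item[(ii)] For fixed $A>0$ and $n=\lceil A\log N\rceil$, the variable $N(a_{n+1}-a_n)$ converges in law to a centred Gaussian of variance $\theta/(1-\theta)$.
\end{itemize}
\end{lem}

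By part (i), it is enough to prove \eqref{eq:edge} and Theorem \ref{thm:crit} for admissible sequences.

\subsection{Proof of Theorem \ref{thm:triangle}}

Let $k=\lceil\alpha N\rceil$. The following lemma supplies general position.

\begin{lem}\label{lem:trans}
For every sufficiently small $\eps>0$ there are $L\in\mathbb N$ and $\delta\in(0,1)$ such that the following holds whp. For all $N\times k$ matrices $\Phi,\Psi$ with orthonormal columns, at least $(1-\eps)L^2$ of the pairs $(a,b)\in\{1,\dots,L\}^2$ satisfy
\begin{equation}\label{eq:trans}
s_{k-\lfloor\eps N\rfloor}\big(\Phi^*X_1^bX_2X_1^a\Psi\big)\ge\delta .
\end{equation}
\end{lem}

Put $\Sigma=\lambda_1+\dots+\lambda_k$ and $f(\alpha)=\frac12\int_0^\alpha\log(1-x)\,dx$. Since the exponents are ordered, it suffices to show that $\Sigma/N\to f(\alpha)$ in probability for every $\alpha$.

\subsubsection{The upper bound}

Whp $\|X_j\|\le3$. For a fixed word $w$ of length $M$, Lemma \ref{lem:adm}(i) shows that the spectral distribution of $Y_w^*Y_w$ converges in probability to the Fuss--Catalan law of order $M$. The image of that law under $x\mapsto x^{1/M}$ is supported in $[0,4]$, and tends to the uniform law on $[0,1]$ as $M\to\infty$ \cite{Ka,HM}. Hence
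\begin{equation}\label{eq:fM}
\frac1{NM}\log\|\wedge^kY_w\|\to f_M(\alpha)\ \text{ in probability},\qquad \lim_{M\to\infty}f_M(\alpha)=f(\alpha).
\end{equation}
Subadditivity gives $\Sigma\le M^{-1}\bE\log\|\wedge^kY_M\|$, and the upper bound follows.

\subsubsection{The lower bound}

The singular values of $X_j$ obey the quarter-circle law, and $N^{-1}\log|\det X_j|$ converges to $-\frac12$, the logarithmic integral of that law. So $\log s$ is uniformly integrable. The quarter-circle density is at most $2/\pi<1$. Hence there is a function $\chi(\eps)$, tending to $0$ with $\eps$, such that whp
\begin{equation}\label{eq:inv}
\|\wedge^iX_j^{-1}\|\le e^N\ \text{ for all }i,\qquad \|\wedge^iX_j^{-1}\|\le e^{\chi(\eps)N}\ \text{ for }i\le\eps N .
\end{equation}

Fix $\eps$, take $L,\delta$ from Lemma \ref{lem:trans}, and let $M$ be a large constant. For $|w|=M$ let $\Phi_w$ consist of the top $k$ right singular vectors of $Y_w$. Let $V$ be any $k$-plane, with orthonormal frame $\Psi$. By Lemma \ref{lem:trans} and Fubini's theorem there is a word $u=u(V)=1^a21^b$ such that \eqref{eq:trans} holds with $\Phi=\Phi_w$ for a set of words $w$ of $\bP$-probability at least $1-\eps$.

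Take such a $w$ and put $i=\lfloor\eps N\rfloor$. There is a subspace $V'\subset V$ of codimension $i$ on which $\|\Phi_w^*Y_uv\|\ge\delta\|v\|$. Therefore
\[
\vol(Y_wY_u|V')\ge\delta^N\,s_{i+1}(Y_w)\cdots s_k(Y_w).
\]
For any invertible $B$, the induced map $V/V'\to BV/BV'$ multiplies volume by at least $\|\wedge^iB^{-1}\|^{-1}$. With \eqref{eq:inv} we obtain
\[
\log\vol(Y_wY_u|V)\ge\log\|\wedge^kY_w\|-\eps NM\log3+N\log\delta-(M+|u|)\chi(\eps)N .
\]
For the remaining words $w$ the left side is at least $-(M+|u|)N$. Since $L$ and $\delta$ do not depend on $M$, \eqref{eq:fM} shows that for large $M$, whp and for all $V$,
\begin{equation}\label{eq:block}
\bE\log\vol(Y_MY_{u(V)}|V)\ge MN\big(f(\alpha)-\chi(\eps)-4\eps\big).
\end{equation}

We now read the random letters in cycles, transporting a $k$-plane. If the current plane is $V$, an attempt consists in reading $|u(V)|\le2L+1$ letters, and it succeeds if they spell $u(V)$. We repeat attempts until one succeeds, then read $M$ more letters and end the cycle. Each attempt succeeds with probability at least $(\min_jp_j)^{2L+1}$. So the number of letters in failed attempts has exponential tails, and its mean is bounded by a constant $C(\eps)$. Each such letter lowers the logarithm of the volume by at most $N$.

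Let $\tau_r\ge rM$ be the end of the $r$-th cycle. By \eqref{eq:block} and the strong Markov property,
\[
\bE\log\|\wedge^kY_{\tau_r}\|\ge-rg,\qquad g=MN\big(\chi(\eps)+4\eps-f(\alpha)\big)+C(\eps)N>0 .
\]
For fixed $X$, the ratio $t^{-1}\log\|\wedge^kY_t\|$ is bounded and tends to $\Sigma$ almost surely, while $\tau_r/r$ is bounded in $L^2$. Thus $\liminf_r\Sigma\,\bE\tau_r/r\ge-g$. Whatever the sign of $\Sigma$, this gives $\Sigma\ge-g/M$. Letting $N\to\infty$, then $M\to\infty$, and finally $\eps\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:edge}}\label{sec:edge}

Fix $k$ and an admissible sequence. By the Perron--Frobenius theorem for positive maps \cite{EH}, there is a matrix $\rho\ge0$ with $\tr\rho=1$ and $\cE(\rho)=\Lambda\rho$. For an $N\times k$ matrix $\Psi$ put
\[
\Theta_t=\Lambda^{-t}\Psi^*Y_t^*Y_t\Psi,\qquad
\Gamma_t=\Lambda^{-t}\Psi^*Y_t^*\rho Y_t\Psi,\qquad
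\Delta_t=\Gamma_{t+1}-\Gamma_t .
\]
The process $\Gamma_t$ is a martingale. Let $\sS$ denote the flip $x\otimes y\mapsto y\otimes x$.

\begin{lem}\label{lem:mom}
For each $q\ge1$ there is $A$, depending only on $p$ and $q$, such that with $n=\lceil A\log N\rceil$,
\begin{equation}\label{eq:Lambda}
\Lambda=a_{n+1}/a_n+O(N^{-2})=1+O_\prec(N^{-1}),\qquad\rho\prec1,
\end{equation}
and, uniformly for $\|\Psi\|\le2$,
\begin{gather}
\bE\|\Delta_n\|^{2q}+\bE\|\Theta_n-\Gamma_n\|^{2q}\prec N^{-q},\label{eq:high}\\
\bE\,\Delta_n\otimes\Delta_n=N^{-1}\sS\,\bE\,\Gamma_n\otimes\Gamma_n+O_\prec(N^{-2}).\label{eq:second}
\end{gather}
\end{lem}

Call a subspace \emph{$h$-stable} if $\|Y_uv\|\ge\frac12\|v\|$ for all its vectors $v$ and all words with $|u|\le h$.

\begin{lem}\label{lem:stable}
Let $h$ be fixed and satisfy $8kh^2p_*^h<1$. For all large $N$ and every $k$-plane $V\subset\C^N$,
\[
\bP(Y_hV\text{ is $h$-stable})\ge\tfrac12 .
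\]
\end{lem}

By \eqref{eq:Lambda} and (A1), $N\log\Lambda=N(a_{n+1}-a_n)+o(1)$. So the second assertion of Theorem \ref{thm:edge} follows from Lemma \ref{lem:adm}. We turn to \eqref{eq:edge}.

\subsubsection{Regular times}

Fix a small $\eps>0$ and take $n$ from Lemma \ref{lem:mom} with $q\ge6/\eps$. Let $\Psi$ have full rank. For $t\ge n$ let $\mathcal A_t$ be the event that
\[
\pm\Delta_t\le N^{-1/2+\eps}\,\Theta_{t-n},\qquad\pm(\Theta_t-\Gamma_t)\le N^{-1/2+\eps}\,\Theta_{t-n}
\]
as Hermitian forms. Applying \eqref{eq:high} to an orthonormal frame of the plane at time $t-n$ gives
\begin{equation}\label{eq:At}
\bP(\mathcal A_t^c\mid\cF_{t-n})\le N^{-10}.
\end{equation}
Put $\delta=2N^{-1/2+2\eps}$. We call a time $t$ \emph{regular} if
\[
\pm\Delta_t\le\delta\,\Gamma_t,\qquad\pm(\Theta_t-\Gamma_t)\le\delta\,\Gamma_t,
\]
and a \emph{restart} if $\Theta_s\le N^\eps\Theta_t$ for all $s\in[t-n,t]$.

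\emph{If $t_0$ is a restart and $\mathcal A_t$ holds for $t_0\le t\le t_1$, then all these times are regular.} Indeed, $\mathcal A_{t_0}$ gives $\Gamma_{t_0}\ge(1-\delta)\Theta_{t_0}$. Hence $\Theta_s\le\frac32N^\eps\Gamma_{t_0}$ for $s\in[t_0-n,t_0]$, and $t_0$ is regular. Suppose that $t_0,\dots,t-1$ are regular, and let $s=\max(t_0,t-n)$. Then $\Gamma_s\le(1-\delta)^{-n}\Gamma_t$. Also $\Theta_{t-n}\le\frac32N^\eps\Gamma_s$, by the bound just obtained if $s=t_0$ and by regularity of $s$ otherwise. So $\Theta_{t-n}\le2N^\eps\Gamma_t$, and $\mathcal A_t$ shows that $t$ is regular.

Restarts are frequent. Choose $h$ in Lemma \ref{lem:stable} so large that $r=\lceil n/h\rceil$ satisfies $4^r\le N^{\eps/2}$. Conditionally on $\cF_s$, the planes at the times $s+h,\dots,s+rh$ are all $h$-stable with probability at least $2^{-r}\ge N^{-\eps}$. On this event, with $t=s+h+n$,
\[
\Theta_t\ge\Lambda^{-n}4^{-r}\Theta_{t-n}.
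\]
Together with \eqref{eq:norm} and \eqref{eq:Lambda}, this shows that $t$ is a restart. Repeating the trial on disjoint intervals, we see that any interval of length $N$ contains a restart with probability at least $1-e^{-\sqrt N}$. By \eqref{eq:At}, for every $\Psi$ of full rank and every $t\ge2N$,
\begin{equation}\label{eq:reg}
\bP\big(\text{all times in }[t-n,t+1]\text{ are regular}\big)\ge1-N^{-8}.
\end{equation}

\subsubsection{The covariance and the drift}

Let $\mathcal C_t$ be the event $\frac12\Theta_t\le\Gamma_t\le2\Theta_t$, which holds at regular times. Let $t$ satisfy \eqref{eq:reg}. Suppose that $\mathcal B\subset\mathcal C_{t-n}$ has probability at least $1-N^{-8}$, that $R^*R=\Gamma_{t-n}$ on $\mathcal B$, and that $\mathcal B$ and $R$ are $\cF_{t-n}$-measurable. Put
\[
\hat\Delta_t=1_{\mathcal B}\,(R^*)^{-1}\Delta_tR^{-1},\qquad\hat\Gamma_t=1_{\mathcal B}\,(R^*)^{-1}\Gamma_tR^{-1}.
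\]
Both matrices are $O_\prec(1)$ for all values of the letters. On the intersection of $\mathcal B$ with the event in \eqref{eq:reg} we have $\hat\Gamma_t=I+O(n\delta)$. Apply Lemma \ref{lem:mom} to the frame $\Lambda^{-(t-n)/2}Y_{t-n}\Psi R^{-1}$, whose norm is at most $\sqrt2$ on $\mathcal B$. We obtain
\begin{equation}\label{eq:cov}
\bE\|\hat\Delta_t\|^4\prec N^{-2},\qquad
\bE\big\|\bE[\hat\Delta_t\otimes\hat\Delta_t\mid\cF_{t-n}]-N^{-1}\sS\big\|\le N^{-3/2+3\eps}.
\end{equation}

Define $H_t=\log\det\Gamma_t$ on $\mathcal C_t$ and $H_t=\log\det\Theta_t$ otherwise. Then $|H_t-\log\det\Theta_t|\le k\log2$, and $|H_{t+1}-H_t|=O(\log N)$ by (A4). Take $\mathcal B=\mathcal C_{t-n}$ and $R=\Gamma_{t-n}^{1/2}$. On the event in \eqref{eq:reg}, Taylor expansion gives
\[
H_{t+1}-H_t=1_{\mathcal C_t}\Tr(\Gamma_t^{-1}\Delta_t)-\tfrac12\Tr\hat\Delta_t^2+O(n\delta^3).
\]
The first two terms on the right are $O_\prec(1)$ everywhere, and the first has mean zero. Since $\Tr\hat\Delta_t^2=\Tr(\sS\,\hat\Delta_t\otimes\hat\Delta_t)$ and $\Tr\sS^2=k^2$, we conclude from \eqref{eq:cov} that
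\begin{equation}\label{eq:drift}
\bE[H_{t+1}-H_t]=-\frac{k^2}{2N}+O(N^{-3/2+7\eps}),
\end{equation}
uniformly in $\Psi$ and $t\ge2N$.

Now let $\Psi$ be a uniformly random orthonormal frame. For any invertible $Y$,
\[
\|\wedge^kY\|^2\,|\det\Phi^*\Psi|^2\le\det(\Psi^*Y^*Y\Psi)\le\|\wedge^kY\|^2,
\]
where $\Phi$ holds the top $k$ right singular vectors of $Y$. The mean of $\log|\det\Phi^*\Psi|$ is finite and independent of $\Phi$. Hence the mean of $H_t/t$ tends to $2(\lambda_1+\dots+\lambda_k)-k\log\Lambda$ as $t\to\infty$. By \eqref{eq:drift},
\[
\lambda_1+\dots+\lambda_k=\frac k2\log\Lambda-\frac{k^2}{4N}+O(N^{-3/2+7\eps}).
\]
Subtracting the same formula for $k-1$ proves \eqref{eq:edge}, since $\eps$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{thm:crit}}

We keep the notation of Section \ref{sec:edge}. Let $\Psi$ have independent complex Gaussian entries of variance $1/N$, independent of the letters, and include it in $\cF_0$.

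\subsubsection{Convergence of Gram matrices}

By (A1), \eqref{eq:norm} and concentration of Gaussian quadratic forms, $\|\Theta_s-I\|\le N^{-1/4}$ for all $s\le n$ with probability at least $1-N^{-10}$. On this event $n$ is a restart. By \eqref{eq:At}, all times in $[n,M+1]$ are then regular outside an event of probability $N^{-8}$, and $\Gamma_n\to I$ in probability.

For $t\ge n$ let $\mathcal B_t\in\cF_t$ be the event that $\mathcal C_t$ holds and the times $n,\dots,t-1$ are regular. Define
\[
R_n=\Gamma_n^{1/2},\qquad\xi_t=1_{\mathcal B_t}(R_t^*)^{-1}\Delta_tR_t^{-1},\qquad R_{t+1}=(I+\xi_t)^{1/2}R_t .
\]
By induction $R_t^*R_t=\Gamma_t$ on $\mathcal B_t$. The $\xi_t$ are martingale differences. They are $O_\prec(1)$ everywhere, and of norm at most $\delta$ when all times are regular.

For $t\ge2n$ use \eqref{eq:cov} with $\mathcal B=\mathcal B_{t-n}$ and $R=R_{t-n}$. When all times are regular, $\xi_t^{\otimes2}=\hat\Delta_t^{\otimes2}+O(n\delta^3)$. The variables $\hat\Delta_t^{\otimes2}-\bE[\hat\Delta_t^{\otimes2}\mid\cF_{t-n}]$ have second moments $O_\prec(N^{-2})$, and they are orthogonal when their indices differ by more than $n$. Consequently
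\[
\sum_{n\le t<sM}\xi_t\otimes\xi_t\longrightarrow s\gamma\,\sS\quad\text{in probability},\qquad0\le s\le1 .
\]
By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, the partial sums of the $\xi_t$, on the time scale $t/N$, converge to the Hermitian Brownian motion $W$ with $dW\otimes dW=\sS\,ds$. Moreover,
\[
R_{t+1}-R_t=\big(\tfrac12\xi_t-\tfrac18\xi_t^2+O(\|\xi_t\|^3)\big)R_t .
\]
The stability theorem for stochastic equations \cite[Theorem 5.4]{KP} shows that $R_M$ converges in law to $R(\gamma)$, where
\[
dR=\big(\tfrac12\,dW-\tfrac k8\,ds\big)R,\qquad R(0)=I .
\]
Since $M$ is regular with probability tending to one,
\begin{equation}\label{eq:gram}
\Theta_M\longrightarrow R(\gamma)^*R(\gamma)\qquad\text{in law}.
\end{equation}

The same limit holds for independent Ginibre factors, with $\Lambda=1$ and $\rho=I$. In that case the $\xi_t$ are independent, each $I+\xi_t$ is a normalized $k\times k$ Wishart matrix with $N$ degrees of freedom, and $\xi_t\otimes\xi_t$ has mean $\sS/N$.

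\subsubsection{Passage to singular values}

In either model let $x_1\ge\dots\ge x_N$ be the eigenvalues of $N^{-1}\Lambda^{-M}Y_M^*Y_M$, and let $x=\operatorname{diag}(x_i)$. By unitary invariance $\Theta_M=g^*xg$, where $g$ is an $N\times k$ standard complex Gaussian matrix independent of $x$.

For $k=1$, the Paley--Zygmund inequality gives $\Theta_M\ge\frac12\Tr x$ with conditional probability at least $\frac18$. So $\Tr x$ is tight, by \eqref{eq:gram}. For general $k$, the nonzero eigenvalues of $\Theta_M/k$ are those of $x^{1/2}(gg^*/k)x^{1/2}$, and
\[
\mathrm E_g\big\|x^{1/2}(gg^*/k)x^{1/2}-x\big\|_2^2=(\Tr x)^2/k .
\]
By Weyl's inequality, for each fixed $r$ the $r$ largest eigenvalues of $\Theta_M/k$ approximate $x_1,\dots,x_r$ in probability as $k\to\infty$, uniformly in large $N$. In view of \eqref{eq:gram}, the vector $(x_1,\dots,x_r)$ therefore has the same limit law in both models.

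Since $rx_r\le\Tr x$, the number of $x_i$ above any positive level is tight. Hence the point processes $\{\log x_i\}$ of the two models have the same limit, and so do their largest points. For independent factors these limits were recalled after \eqref{eq:K}. This proves the theorem. \qed

\section{Proofs of Lemmas \ref{lem:adm}--\ref{lem:stable}}\label{sec:lemmas}

\subsection{The genus expansion and the proof of Lemma \ref{lem:adm}}

We call a matrix $Y_w$ or $Y_w^*$, with $w$ short and nonempty, a \emph{block}. We allow extra letters standing for further independent Ginibre matrices. Let $Z_1,\dots,Z_r$ be traces of products of blocks, with a fixed total number $b$ of blocks. Wick's formula expresses their joint cumulant as
\[
\kappa(Z_1,\dots,Z_r)=\sum_{g\ge0}\nu_gN^{2-2g-r},
\]
where $\nu_g$ counts the connected pairings of genus $g$ that match each $X_j$ with an $X_j^*$; see \cite{MS}. If there are $e$ pairs, such a pairing has $F=e+2-2g-r$ faces. We claim that
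\begin{equation}\label{eq:count}
\nu_g\le(e^2+1)^{4b+4g}.
\end{equation}

The faces partition the $2e$ gaps between consecutive letters. At most $b$ faces contain a gap between two blocks. Every other face alternates between gaps in starred and in unstarred blocks, and so has even length. If $F_2$ of these other faces have length two, then $F\le b+F_2+(2e-2F_2)/4$. This gives $e-F_2\le4b+4g$. When the gap to the right of an unstarred letter belongs to one of these $F_2$ faces, the partner of that letter is determined by the partner of its right neighbour. The pairing is thus determined by the other $e-F_2$ unstarred letters and their partners, and \eqref{eq:count} follows. Since $e=O(\log N)$, we obtain
\begin{equation}\label{eq:cum}
\kappa(Z_1,\dots,Z_r)=N^{2-r}\big(\nu_0+O(N^{-2}\log^CN)\big),\qquad\nu_0\le\log^CN,
\end{equation}
uniformly in the words.

We need two planar counts.

(a) Consider the single trace $\Tr(Y_w^*Y_w)^q$. In a planar pairing the letters between two partners are half starred and half unstarred. So the $i$-th letter of a block $Y_w$ is paired with the $i$-th letter of a block $Y_w^*$. Thus $\nu_0$ is the same as for a word with distinct letters, namely the Fuss--Catalan number in (A1). Likewise, for $|v|=|w|$ the trace $\Tr Y_v^*Y_w$ has $\nu_0=1_{v=w}$.

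(b) Consider the two traces $\Tr Y_v^*Y_w$ and $\Tr Y_{v'}^*Y_{w'}$, with $|v|=|w|$ and $|v'|=|w'|$. Then $\nu_0$ is the number of pairs of nonempty intervals $J,J'$ of positions such that
\begin{equation}\label{eq:annular}
v=w\text{ outside }J,\qquad v'=w'\text{ outside }J',\qquad w_J=v'_{J'},\qquad v_J=w'_{J'} .
\end{equation}
Indeed, the letters paired within one trace form balanced arcs between consecutive letters that are paired with the other trace. Each such arc is symmetric about one of the two junctions of the blocks. The remaining letters occupy an interval $J$, respectively $J'$, in both blocks. They must be matched in reversed cyclic order, which can be done in at most one way.

\paragraph{Proof of part (i).}
By \eqref{eq:cum} and (a), the difference in (A1) has all its moments bounded by powers of $\log N$. There are polynomially many words of length at most $A\log N$. So for fixed $q,A,\eps$ the bound (A1) holds whp. Condition (A3) holds almost surely by \cite{HT}. The standard bound $\mathbb P(s_N(X_j)\le t)\le N^2t^2$ gives $\|X_j^{-1}\|\le N^2$ whp.

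For (A2) put $\ell=\ell_m$. The Hilbert--Schmidt inner product of the maps $B\mapsto(Y^*)^{\otimes m}BY^{\otimes m}$ associated with two matrices $Y,Y'$ is $|\Tr Y^*Y'|^{2m}$. Hence
\begin{equation}\label{eq:HS}
\mathbb E\big\|\cE_m^{2\ell+1}-\cE_m^\ell\mathcal G_m\cE_m^\ell\big\|_{\mathrm{HS}}^2
=\bE\big[I(v,w)-I(\tilde v,w)-I(v,\tilde w)+I(\tilde v,\tilde w)\big],
\end{equation}
where $I(v,w)=\mathbb E|\Tr Y_v^*Y_w|^{2m}$. Here $v,w$ are independent random words of length $2\ell+1$, and $\tilde v,\tilde w$ are obtained by replacing their middle letters by two different extra letters.

Call $(v,w)$ exceptional if two different windows of length $\lfloor\ell/2\rfloor$, in the same word or not, spell the same word. Revealing the letters in order, we see that this has probability at most
\[
(4\ell+2)^2p_*^{\lfloor\ell/2\rfloor}\le N^{-2m-2}.
\]
By \eqref{eq:cum} we always have $I\le N^{2m}\log^CN$, so exceptional pairs contribute $O(N^{-1})$ to \eqref{eq:HS}.

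For any other pair let $a,a'<\ell/2$ be the lengths of the longest common prefix and suffix of $v$ and $w$. Replacing middle letters changes neither $a$ nor $a'$, and creates no repeated window. Let $Z$ be any of the four traces in \eqref{eq:HS}. Every interval in \eqref{eq:annular} has length at least $\ell$. So (b) gives $\nu_0=0$ for $(Z,Z)$. For $(Z,\bar Z)$ it forces $J=J'$, and gives $\nu_0=(1+a)(1+a')$. All other cumulants are $O(N^{-1}\log^CN)$. In all four cases, therefore,
\[
I=m!\,(1+a)^m(1+a')^m+O(N^{-1}\log^CN),
\]
and the main terms cancel in \eqref{eq:HS}. By Markov's inequality (A2) holds whp. The Borel--Cantelli lemma and a diagonal argument now prove (i).

\paragraph{Proof of part (ii).}
We have $Na_n=\bE\Tr Y_n^*Y_n$. By \eqref{eq:cum}, the mean of $N(a_{n+1}-a_n)$ and its cumulants of order at least three tend to zero. Two independent words of length $i$ agree with probability $\theta^i$. So (b) gives, for $n,n'=O(\log N)$,
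\[
\operatorname{Cov}(Na_n,Na_{n'})=\sum_{i\ge1}(n-i+1)_+(n'-i+1)_+\,\theta^i+o(1).
\]
The variance of $N(a_{n+1}-a_n)$ is thus $\sum_{i=1}^{n+1}\theta^i+o(1)$, which tends to $\theta/(1-\theta)$. \qed

\subsection{Proof of Lemma \ref{lem:trans}}

Put $\eta=\eps^2/1000$. Choose disjoint closed intervals $J_1<\dots<J_r$ in $(0,1)$, of length at most $\eta$, whose union has measure at least $1-\eta$. Let $n_i$ be the number of eigenvalues of $X_1$ with modulus in $J_i$, and let $E$ be the sum of the eigenspaces of all these eigenvalues. By the circular law, whp $n_i\le3\eta N$ and $\dim E\ge(1-3\eta)N$.

\paragraph{A bounded block diagonalization.}
We claim that for some $K=K(\eps)$ there is whp an isomorphism $Q:\bigoplus_i\C^{n_i}\to E$ with
\begin{equation}\label{eq:Q}
\|Q\|,\|Q^{-1}\|\le K,\qquad Q^{-1}X_1Q=D=D_1\oplus\dots\oplus D_r,
\end{equation}
such that the singular values of $D_i$ lie in a fixed interval $J_i'\supset J_i$. The $J_i'$ are disjoint compact subintervals of $(0,1)$.

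In the Schur form of a Ginibre matrix, the entries above the diagonal are independent Gaussians of variance $1/N$, independent of the eigenvalues \cite[Chapter 6]{HKPV}. This remains true when the order of the eigenvalues is prescribed as a function of the spectrum. So $X_1|_E$ is unitarily equivalent to $D_0+T$. Here $D_0$ is diagonal, with its entries grouped according to $J_1,\dots,J_r$, and $T$ is strictly upper triangular and Gaussian.

Divide the indices into at most $2/\beta$ consecutive intervals of length at most $\beta N$. Whp $\|T\|\le3$, and the corresponding diagonal blocks of $T$ have norm at most $3\sqrt\beta$. Conjugate by the diagonal matrix equal to $\kappa^i$ on the $i$-th interval, where $\kappa<1$. This fixes $D_0$ and the diagonal blocks of $T$, and multiplies every other block of $T$ by at most $\kappa$. Choosing $\beta$ and then $\kappa$ small, we arrive at $D_0+T'$ with $\|T'\|$ below any prescribed constant. The condition number of the conjugation does not depend on $N$.

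Let $\pi_i$ be the coordinate projection onto $\C^{n_i}$. Integrating the resolvent over circles that separate the annuli, we find Riesz projections $\pi_i'=\pi_i+O(\|T'\|)$ of $D_0+T'$. The matrix $\sum_i\pi_i'\pi_i=I+O(\|T'\|)$ conjugates $D_0+T'$ to a block diagonal matrix $D_0+O(\|T'\|)$. This proves the claim.

\paragraph{The effect of a run.}
Let $l=k-\lceil3\eta N\rceil$. For an $l$-plane $W\subset\bigoplus_i\C^{n_i}$ let $P_a$ be the orthogonal projection onto $D^aW$. Fix $i<r$, and put $\pi=\pi_{i+1}+\dots+\pi_r$ and $q(v)=\|\pi v\|^2/\|v\|^2$. Since the $J_i'$ are disjoint, there is a constant $\vartheta>1$ such that
\[
q(Dv)\ge\phi(q(v)),\qquad\phi(q)=\frac{\vartheta q}{1-q+\vartheta q}\ge q+(1-\vartheta^{-1})\,q(1-q).
\]
Let $\mu_1(a)\ge\dots\ge\mu_l(a)$ be the eigenvalues of the compression of $\pi$ to $D^aW$. As $\phi$ is increasing, the minimax principle gives $\mu_m(a+1)\ge\phi(\mu_m(a))$. By telescoping,
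\[
\sum_{a\ge0}\|[P_a,\pi]\|_2^2=2\sum_{a\ge0}\sum_{m}\mu_m(a)(1-\mu_m(a))\le CN .
\]
Summing over $i$ yields
\begin{equation}\label{eq:graded}
\sum_{a\ge0}\Big\|P_a-\sum_i\pi_iP_a\pi_i\Big\|_2^2\le C(\eps)N .
\end{equation}

Given $\zeta\in(0,1)$, take $L\ge2C(\eps)/(\eps\zeta^2)$. For all but $\eps L/2$ of the $a\le L$, the corresponding term in \eqref{eq:graded} is at most $\zeta^2N$. Block diagonal Hermitian matrices form a real vector space of dimension $\sum n_i^2\le3\eta N^2$. So the rank $l$ projections within distance $\zeta\sqrt N$ of this space have a $4\zeta\sqrt N$-net of cardinality at most $(3/\zeta)^{3\eta N^2}$.

Measure the distance between planes by the Hilbert--Schmidt distance of their projections. The map $W\mapsto QW$ is $K^2$-Lipschitz, because
\[
(I-P_{QW'})P_{QW}=(I-P_{QW'})\,Q\,(I-P_{W'})P_W\,Q^{-1}P_{QW}.
\]
We have thus found a family $\mathcal N$ of at most $(3/\zeta)^{3\eta N^2}$ planes of dimension $l$, depending only on $X_1$, with the following property. For every $l$-plane $W\subset E$ and all but $\eps L/2$ of the $a\le L$, the plane $X_1^aW$ is within $4K^2\zeta\sqrt N$ of $\mathcal N$. The same construction for $X_1^*$ gives a subspace $E'$ and a family $\mathcal N'$. By \eqref{eq:Q}, the least singular values of $X_1^a|_E$ and $(X_1^*)^a|_{E'}$ for $a\le L$ are bounded below by a constant $c(\eps,L)>0$.

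\paragraph{General position.}
Condition on $X_1$. The compression $G$ of $X_2$, from a plane of $\mathcal N$ to a plane of $\mathcal N'$, is an $l\times l$ Gaussian matrix. Put $j=\lfloor\eps N/8\rfloor$, and let $G'$ consist of the first $l-j$ columns of $G$. Then $\det(NG'^*G')$ is a product of independent Gamma variables with parameters $j+1,\dots,l$. Hence
\[
\mathbb E\det(G'^*G')^{-j}\le(N^j/j!)^N\le e^{N^2}.
\]
If $\|X_2\|\le3$ and $G$ has $2j$ singular values at most $\sqrt\zeta$, then $\det G'^*G'\le9^N\zeta^j$. This has probability at most $30^{N^2}\zeta^{j^2}$. Since $6\eta<\eps^2/64$, the union bound over $\mathcal N\times\mathcal N'$ tends to zero if $\zeta$ is small enough.

Moving both planes by $4K^2\zeta\sqrt N$ changes $P_{W'}X_2P_W$ by a matrix of Hilbert--Schmidt norm at most $24K^2\zeta\sqrt N$. Such a matrix has at most $(48K^2)^2\zeta N$ singular values above $\sqrt\zeta/2$. As $K$ does not depend on $\zeta$, this number is at most $j$ for small $\zeta$. So whp the compression of $X_2$ between any two planes that close to $\mathcal N$ and $\mathcal N'$ has at least $l-3j$ singular values no smaller than $\sqrt\zeta/2$.

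Finally, given $\Psi$ and $\Phi$, choose $l$-planes $W\subset E\cap\operatorname{ran}\Psi$ and $W'\subset E'\cap\operatorname{ran}\Phi$. For at least $(1-\eps)L^2$ pairs $(a,b)$, the preceding statement applies to $X_1^aW$ and $(X_1^*)^bW'$. The compression of $X_1^bX_2X_1^a$ from $W$ to $W'$ then has $l-3j\ge k-\lfloor\eps N\rfloor$ singular values no smaller than $\delta=c(\eps,L)^2\sqrt\zeta/2$. This proves \eqref{eq:trans}. \qed

\subsection{Proof of Lemma \ref{lem:mom}}

In this subsection all exponents $n$ are $O(\log N)$.

\paragraph{Reduction to traces.}
Define $U$ on $\C^{S_m}$ by $Ue_\sigma=N^{-m/2}\sigma$, so that $\mathcal G_m=UU^*$. For any $N\times N$ matrix $B$, the trace $\Tr(\sigma B^{\otimes m})$ is the product of $\Tr B^{|c|}$ over the cycles $c$ of $\sigma$. Hence (A1) and \eqref{eq:norm} give
\begin{equation}\label{eq:UEU}
U^*\cE_m^nU=I+O_\prec(N^{-1}),\qquad\cE_m^n\prec1 .
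\end{equation}
We claim that for each $K$ there is $A=A(p,m,K)$ such that for $n\ge A\log N$,
\begin{equation}\label{eq:skeleton}
\big\|\cE_m^n-\cE_m^nU\,(U^*\cE_m^nU)^{-1}\,U^*\cE_m^n\big\|\le N^{-K}.
\end{equation}

By (A2), the map $\cE_m^{2\ell_m+1}$ is within $O_\prec(N^{-1/3})$ of a map of rank at most $m!$. So its exterior power of order $m!+1$ has norm at most $N^{-1/4}$. For $n\ge r(2\ell_m+1)$ it follows that $\wedge^{m!+1}\cE_m^n\prec N^{-r/4}$. By \eqref{eq:UEU} the first $m!$ singular values of $\cE_m^n$ are at least $\frac12$. Hence $\cE_m^n=\mathcal K+O_\prec(N^{-r/4})$ with $\mathcal K$ of rank at most $m!$. For such a map, with $U^*\mathcal KU$ invertible, the identity $\mathcal K=\mathcal KU(U^*\mathcal KU)^{-1}U^*\mathcal K$ holds exactly. All its factors are $O_\prec(1)$, so \eqref{eq:skeleton} follows on taking $r$ large.

Below we take $K=4q+10$ and let $A$ be large enough for $m=1,2$ and $2q$.

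\paragraph{Proof of \eqref{eq:Lambda}.}
For $m=1$, \eqref{eq:skeleton} reads
\begin{equation}\label{eq:rankone}
\cE^n(B)=a_n^{-1}\tr(\cE^n(B))\,\cE^n(I)+O(N^{-K}\|B\|_2),
\end{equation}
and $a_n=1+O_\prec(N^{-1})$ by (A1). The trace of $\cE^n$, as a map on a space of dimension $N^2$, is therefore $a_{2n}/a_n+o(1)\ge\frac12$. So $\Lambda^n\ge1/(2N^2)$. Taking $B=\rho$ in \eqref{eq:rankone} and using $\|\rho\|_2\le N$, we find
\[
\rho=a_n^{-1}\cE^n(I)+O(N^{3-K}).
\]
Since $\Lambda=\tr\cE(\rho)$, this proves \eqref{eq:Lambda}. With (A1) it also gives
\begin{equation}\label{eq:trrho}
\Tr Y_w^*\rho Y_w=N+O_\prec(1)\qquad\text{for short words}.
\end{equation}

\paragraph{Proof of \eqref{eq:high}.}
Both $\Theta_n-\Gamma_n$ and $\Delta_n$ have the form $\Lambda^{-n}\Psi^*Y_n^*BY_n\Psi$. For the first, $B=I-\rho$. For the second, $B=\Lambda^{-1}X_j^*\rho X_j-\rho$ with $j=\omega_{n+1}$, which is independent of $Y_n$. Each of these $d+1$ matrices $B$ is Hermitian and $O_\prec(1)$. By (A1), \eqref{eq:Lambda} and \eqref{eq:trrho}, each satisfies $\Tr Y_w^*BY_w\prec1$ for short words.

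Take $m=2q$. A permutation in $S_m$ has at most $q$ cycles of length greater than one. So $\Tr\big(\sigma\,\cE_m^n(B^{\otimes m})\big)\prec N^q$ for every $\sigma$. By \eqref{eq:UEU} and \eqref{eq:skeleton},
\[
\cE_m^n(B^{\otimes m})=\sum_\sigma c_\sigma\,\cE_m^n(\sigma)+O_\prec(N^{q-K}),\qquad c_\sigma\prec N^{-q}.
\]
Each matrix $\cE_m^n(\sigma)$ has operator norm $O_\prec(1)$, by \eqref{eq:norm}. Evaluating on $v^{\otimes m}$ gives
\[
\bE\langle v,Y_n^*BY_nv\rangle^{2q}\prec N^{-q}
\]
uniformly over all unit vectors $v\in\C^N$. Polarization yields \eqref{eq:high}.

\paragraph{Proof of \eqref{eq:second}.}
Let $m=2$ and $P_\pm=(I\pm\sS)/2$. These projections span the range of $U$ and commute with every $Y\otimes Y$. So \eqref{eq:skeleton} becomes
\[
\cE_2^n(B)=\sum_\pm\frac{\Tr P_\pm\cE_2^n(B)}{\Tr\cE_2^n(P_\pm)}\,\cE_2^n(P_\pm)+O(N^{-K}\|B\|_2).
\]
With $B=\cE_2(P_\pm)$ we get
\[
\cE_2^{n+1}(P_\pm)=\Lambda_\pm\cE_2^n(P_\pm)+O_\prec(N^{1-K}),\qquad
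\Lambda_\pm=\frac{\Tr\cE_2^{n+1}(P_\pm)}{\Tr\cE_2^n(P_\pm)} .
\]
Now take $B=\rho\otimes\rho$ and apply $\cE_2$ once more. The result is
\begin{equation}\label{eq:step}
\cE_2^{n+1}(\rho\otimes\rho)=(\Lambda_+P_++\Lambda_-P_-)\,\cE_2^n(\rho\otimes\rho)+O(N^{-2}).
\end{equation}
By (A1), $\tr Y_n^*Y_n=1+O_\prec(N^{-1})$ has variance $O_\prec(N^{-2})$ under $\bP$, and $\tr(Y_n^*Y_n)^2=n+1+O_\prec(N^{-1})$. Hence
\[
\frac2{N^2}\Tr\cE_2^n(P_\pm)=\bE\Big[(\tr Y_n^*Y_n)^2\pm\frac1N\tr(Y_n^*Y_n)^2\Big]
=a_n^2\Big(1\pm\frac{n+1}N\Big)+O_\prec(N^{-2}).
\]
With \eqref{eq:Lambda} this gives $\Lambda_\pm=\Lambda^2(1\pm N^{-1})+O_\prec(N^{-2})$. Compressing \eqref{eq:step} by $\Psi\otimes\Psi$, we obtain
\[
\bE\,\Gamma_{n+1}^{\otimes2}=(I+N^{-1}\sS)\,\bE\,\Gamma_n^{\otimes2}+O_\prec(N^{-2}).
\]
Since $\Gamma_t$ is a martingale, $\bE\Delta_n^{\otimes2}=\bE\Gamma_{n+1}^{\otimes2}-\bE\Gamma_n^{\otimes2}$, and \eqref{eq:second} follows. \qed

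\subsection{Proof of Lemma \ref{lem:stable}}

\paragraph{Passage to the free model.}
Suppose that the assertion fails for planes $V^{(N)}$ along infinitely many $N$. After passing to a subsequence, there are a set $\mathcal W$ of words of length $h$ with $\bP(\mathcal W)>\frac12$, and a word $u(w)$ of length at most $h$ for each $w\in\mathcal W$, such that $Y_{u(w)}$ maps some unit vector of $Y_wV^{(N)}$ to a vector of norm less than $\frac12$.

Let $\mathcal H$ be an ultraproduct of the spaces $\C^N$ along this subsequence. By (A3), the $X_j$ define a representation of $C^*(c_1,\dots,c_d)$ on $\mathcal H$. The planes $Y_wV^{(N)}$ define $k$-planes $V_w\subset\mathcal H$ with
\[
c_jV_w\subset V_{wj}.
\]
The inclusion can be strict, since $c_j$ may have a kernel in $\mathcal H$. Writing $c_u$ for the analogue of $Y_u$, for each $w\in\mathcal W$ there is a unit vector $v\in V_w$ with
\begin{equation}\label{eq:bad}
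\|c_{u(w)}v\|\le\tfrac12 .
\end{equation}

On the full Fock space over $\C^{2d}$ the circular elements are realized as
\[
c_j=\ms_j+\mt_j^*,
\]
where the creation operators $\ms_1,\dots,\ms_d,\mt_1,\dots,\mt_d$ are isometries with mutually orthogonal ranges \cite{MS}. A representation of a $C^*$-subalgebra extends to a representation of the whole algebra on a larger Hilbert space \cite[2.10.2]{Di}. After enlarging $\mathcal H$, we may therefore assume that the $\ms_j$ and $\mt_j$ act on it.

\paragraph{A decreasing quantity.}
Let $\sT=\sum_j\mt_j\mt_j^*$. It is an orthogonal projection, and $\sT\ms_j=0$. For a finite-dimensional subspace $V$ put $\mu(V)=\Tr(P_V\sT)$.

Let $v$ be a unit vector, and set $y=\|\mt_j^*v\|^2$ and $x=\|(I-\sT)\mt_j^*v\|$. Then
\[
\|\sT c_jv\|^2=y-x^2,\qquad\|(I-\sT)c_jv\|\ge1-x\ge0 .
\]
The identity $y(1-x)^2-(1-y)(y-x^2)=(x-y)^2$ now shows that
\begin{equation}\label{eq:rayleigh}
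\|\sT c_jv\|^2\le\|\mt_j^*v\|^2\,\|c_jv\|^2 .
\end{equation}

Decompose $V_w=V'\oplus V''$ orthogonally, with $V'=V_w\cap\ker c_j$. The map $c_j$ is a bijection from $V''$ to $c_jV''$. By \eqref{eq:rayleigh} and the minimax principle, $\mu(c_jV'')\le\Tr(P_{V''}\mt_j\mt_j^*)$. For $v\in V'$ we have $\|\mt_j^*v\|=\|\ms_jv\|=\|v\|$, so $\Tr(P_{V'}\mt_j\mt_j^*)=\dim V'$. The orthogonal complement of $c_jV''$ in $V_{wj}$ has dimension $\dim V'$, and contributes at most that much to $\mu(V_{wj})$. Hence
\[
\mu(V_{wj})\le\Tr(P_{V_w}\mt_j\mt_j^*),\qquad\text{and so}\qquad\sum_{j=1}^d\mu(V_{wj})\le\mu(V_w).
\]
It follows that $\sum_{|w|=h}\mu(V_w)\le k$. Each word of length $h$ has probability at most $p_*^h$, so the mean of $\mu(V_w)$ is at most $kp_*^h$. By Markov's inequality some $w\in\mathcal W$ has $\mu(V_w)\le2kp_*^h$.

Since $\mt_i^*\ms_j=0$, every word $u$ of length $r\le h$ satisfies
\[
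c_u=\sum_{a=0}^r\ms_{u_r}\cdots\ms_{u_{a+1}}\,\mt_{u_a}^*\cdots\mt_{u_1}^* .
\]
The term $a=0$ is an isometry. Each other term maps $v$ to a vector of norm at most $\|\sT v\|$. For every unit vector $v\in V_w$ we get
\[
\|c_uv\|\ge1-h\sqrt{2kp_*^h}>\tfrac12,
\]
which contradicts \eqref{eq:bad}. \qed

\section{Edge universality in other product models}\label{sec:other}

\subsection{Deterministic and rounded matrices}

The proofs of \eqref{eq:edge} and Theorem \ref{thm:crit} used only (A1)--(A4). We record this, together with the stability of these conditions.

\begin{prop}
For every admissible sequence, \eqref{eq:edge} holds for all large $N$, and the point process of Theorem \ref{thm:crit} and its largest point converge in $\bP$-law to the limits stated there. If moreover $\|X_j^{-1}\|\le N^2$ and $\|X_j'-X_j\|\le N^{-3}$ for all $j$, then $X'$ is admissible.
\end{prop}

\begin{proof}
Only the second assertion remains. Expand $Y_w'$ in the differences $X_j'-X_j$ and apply \eqref{eq:norm} to the subwords. This gives $Y_w'-Y_w\prec N^{-3}$ for short words. So the traces in (A1) change by $O_\prec(N^{-2})$ and the maps in (A2) by $O_\prec(N^{-3})$. Condition (A3) is unaffected, and $\|X_j'^{-1}\|\le2N^2$.
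\end{proof}

For example, we may round the entries of the Ginibre matrices to the lattice $N^{-4}\mathbb Z[i]$. Up to a scalar, the resulting walk is generated by $d$ matrices with Gaussian integer entries. It still has the exponents \eqref{eq:edge} and the edge kernel $K_\gamma$.

\subsection{Powers of a single matrix}

For $d=1$ the exponents are the logarithms of the moduli of the eigenvalues of $X_1$. The conclusion of Theorem \ref{thm:triangle} is then the circular law, so the triangle law holds for every $d\ge1$. The edge behaves differently. By Rider's theorem \cite{Ri}, $\lambda_1$ is of order $(N^{-1}\log N)^{1/2}$ and has Gumbel fluctuations. Moreover $\lambda_1=\frac12\log\Lambda$ exactly, so \eqref{eq:edge} fails. This agrees with the divergence of the variance $\theta/(1-\theta)$ as $p$ approaches a point mass.

\begin{rmk}
Our local results concern the soft edge with $M$ proportional to $N$. We expect that for $d\ge2$ the Airy limit holds for all $M=o(N)$, and that the bulk limits of \cite{LWZ,LWW} persist as well. These statements are not proved here. They would require estimates like Lemma \ref{lem:mom} for frames whose dimension grows as a power of $N$.
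\end{rmk}

\end{document}
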